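\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\CM{\mathbb{C}} \def\KM{\mathbb{K}} \def\OM{\mathbb{O}}
\def\QM{\mathbb{Q}} \def\ZM{\mathbb{Z}}
\def\BC{\mathcal{B}} \def\CC{\mathcal{C}} \def\EC{\mathcal{E}}
\def\KC{\mathcal{K}} \def\LC{\mathcal{L}} \def\NC{\mathcal{N}}
\def\OC{\mathcal{O}} \def\PC{\mathcal{P}} \def\SC{\mathcal{S}}
\def\ic{\mathbf{IC}} \def\wt{\widetilde} \def\wh{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\begin{abstract}
We classify the simple modules of affine Hecke algebras with equal parameters $q\neq 1$ in every good characteristic. They have the same geometric labels as in characteristic zero, and their characters are determined by the stalks of parity sheaves. Along the way we show that the formal characters of simple modules are linearly independent for all $q\neq\pm1$, including roots of unity.
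\end{abstract}

\title[The modular Deligne--Langlands correspondence]{Parity sheaves and the modular Deligne--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Notation and Results}

Let $G$ be a connected complex reductive group with simply connected derived subgroup, and let $B=TU$ be a Borel subgroup. Write $X$ for the character lattice of $T$, $\Phi\supset\Phi^+\supset\Pi$ for the roots, positive roots and simple roots, and $W$ for the Weyl group, with length function $l$. For a commutative ring $R$ and $q\in R^\times$, the affine Hecke algebra $H_R$ is the tensor product of the group algebra $R[X]=\bigoplus_\mu R\theta_\mu$ and the finite Hecke algebra $\bigoplus_w RT_w$, with
\[
(T_\alpha+1)(T_\alpha-q)=0,\qquad
T_\alpha f-s_\alpha(f)T_\alpha=(q-1)\frac{f-s_\alpha(f)}{1-\theta_{-\alpha}}
\]
for $\alpha\in\Pi$ and $f\in R[X]$. \emph{We assume throughout that $q\neq1$.}

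Over an algebraically closed field $F$, a simple $H_F$-module is finite-dimensional, and the eigenvalues of $F[X]$ on it lie in a single $W$-orbit. Fix $t\in T(F)$ and put $\Lambda=Wt$. Let $\CC_F$ be the category of finite-dimensional modules whose eigenvalues lie in $\Lambda$. The \emph{formal character} of such a module is the list of dimensions of its generalized eigenspaces.

For $F=\CM$, the simple modules are classified geometrically. The centralizer $G_t$ is connected, and it has finitely many orbits on
\[
\NC_q=\{x\in\Lie G \mid x\text{ is nilpotent and }\Ad(t)x=qx\}.
\]
Consider the smooth variety
\[
\wt\NC=\{(x,gB)\in\NC_q\times(G/B)^t\mid x\in\Ad(g)\Lie U\}
\]
and its projection $\pi$ to $\NC_q$. The fiber $\BC_x^t=\pi^{-1}(x)$ is the fixed locus of $t$ in a Springer fiber. Let $\SC_R$ be the direct image under $\pi$ of the constant sheaf $R$, shifted on each component by its dimension.

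A \emph{label} $b=(\OC,\LC)$ consists of an orbit and an irreducible equivariant local system on it. We also write $b=(x,\rho)$, where $x\in\OC$ and $\rho$ is an irreducible representation of the component group $\Gamma_x$ of its stabilizer. Let $\PC$ be the set of labels $b$ for which a shift of $\ic_b$ is a summand of $\SC_\CM$. By Ginzburg's theorem \cite[Ch.~8]{CG}, $\PC$ parametrizes the simple objects of $\CC_\CM$. When $q$ is not a root of unity, Kazhdan and Lusztig \cite{KL} proved the Deligne--Langlands conjecture: $\PC$ consists of all $(x,\rho)$ such that $\rho$ occurs in $H^\bullet(\BC_x^t)$. Xi \cite{Xi} extended this to all $q$ with $\sum_w q^{l(w)}\neq0$. For the remaining $q$, the set $\PC$ can be smaller; see \cite{Gr}.

This paper solves the corresponding problem in positive characteristic, for every $q\ne 1$. For $GL_n$, the classification is due to Ariki and Mathas \cite{AM}. For finite Hecke algebras, the number of simple modules is known to be the same in good characteristic as in characteristic zero \cite{GR,AM,Ge2}. To our knowledge, the affine problem was open in general.

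Let $k=\overline{\mathbb F}_\ell$, let $\OM$ be its ring of Witt vectors, and let $\KM$ be the fraction field of $\OM$. Fix an isomorphism $\overline\KM\cong\CM$. Teichm\"uller lifting lets us regard $q\in k^\times$ and $t\in T(k)$ as points over $\OM$ and over $\CM$, of finite order prime to $\ell$. The complex varieties above and the set $\PC$ are then defined. Reduction of lattices gives the decomposition map
\[
d:K_0(\CC_\CM)\longrightarrow K_0(\CC_k).
\]
We write $\EC_b$ for the parity sheaf \cite{JMW} with coefficients in $\OM$ and label $b$, when it exists.

We will prove the following.

\begin{thm}\label{main}
Let $G$ be a product of general linear groups and simply connected quasi-simple groups not of type $A$. Let $\ell$ be good for $G$, and let $q\in k^\times\smallsetminus\{1\}$ and $t\in T(k)$.
\begin{enumerate}
\item The parity sheaf $\EC_b$ exists for every $b\in\PC$. Up to shift, the complexes $k\otimes\EC_b$ are exactly the indecomposable summands of $\SC_k$. They parametrize the simple objects $L_b^k$ of $\CC_k$. Thus the simple modules over $k$ and over $\CM$ have the same labels.
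\item The coefficient of $[L^k_{b'}]$ in $d[L_b^\CM]$ is the total multiplicity of $\ic_b$ in $\KM\otimes\EC_{b'}$. In particular, $d$ is an isomorphism with unitriangular matrix.
\item For every label $(x,\rho)$, the standard module $M_{x,\rho}=\Hom_{\Gamma_x}(\rho,H^\bullet(\BC^t_x;k))$ lies in $\CC_k$, and
\[
[M_{x,\rho}:L_b^k]=\dim\Hom_{\Gamma_x}\bigl(\rho,H^\bullet(k\otimes\EC_b)_x\bigr).
\]
For $(x,\rho)$ and $b$ in $\PC$, these numbers form a unitriangular matrix. They therefore determine the characters of all simple modules.
\end{enumerate}
\end{thm}

The assumption on the shape of $G$ costs nothing for the classification: by Section~\ref{sec-factors}, the simple modules depend, up to twisting, only on the derived subgroup. The assumption $q\neq1$ is needed already for $GL_2$ with $\ell=2$ and $t=1$.

The passage from even cohomology of fibers to parity sheaves is that of \cite{JMW}. Mautner \cite{Mau} used it for the enhanced nilpotent cone, and Maksimau \cite{Mak} for quiver Hecke algebras; see also \cite{Ch} for $\ZM$-graded Lie algebras. Here it shows only that the modular labels form a subset of $\PC$. The difficulty is to show that no label is lost. Our main tool for this is a statement in characteristic zero.

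\begin{thm}\label{indep}
Let $G$ have simply connected derived subgroup and let $q\in\CM^\times\smallsetminus\{\pm1\}$. Then the formal characters of the simple $H_\CM$-modules are linearly independent.
\end{thm}

This is known in type $A$ (see \cite{GV}), and when $q$ is not a root of unity it goes back to Evens and Mirkovi\'c \cite{EM}. We do not know whether it holds for $q=-1$. For that value, our proof of Theorem~\ref{main} also uses results on cocenters \cite{HN1,HN2} and on finite Hecke algebras of classical type.

The two theorems give an elementary formula for the number of simple modules. Let $[\,\cdot\,]$ be $1$ or $0$ according as the enclosed statement is true or false. For $w\in W$ and $\lambda\in\Lambda$, put
\[
\delta(w,\lambda)=\sum_{\alpha>0,\ w\alpha<0}\bigl([\alpha(\lambda)=q]+[\alpha(\lambda)=q^{-1}]-2[\alpha(\lambda)=1]\bigr).
\]

\begin{cor}
Suppose $q\neq\pm1$. The number of simple objects of $\CC_\CM$, and of $\CC_k$ in the situation of Theorem~\ref{main}, is the rank over $\QM(v)$ of the matrix
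\[
\Bigl(\ \sum_{w\lambda=\mu}v^{\delta(w,\lambda)}\Bigr)_{\lambda,\mu\in\Lambda}.
\]
\end{cor}

\begin{proof}
We will see in Section~\ref{sec-ext} that $\SC_\CM=\bigoplus_{\lambda\in\Lambda}\SC_\lambda$. By Propositions~\ref{basis} and~\ref{ext}, the matrix above is $(1-v^2)^{\dim T}$ times the matrix of graded dimensions of $\Hom^\bullet(\SC_\lambda,\SC_\mu)$. The latter equals $V(v^{-1})^{\mathsf t}\,C(v)\,V(v)$. Here $V$ records the graded multiplicities of $\ic_b$ in $\SC_\lambda$, and $C$ records the graded dimensions of $\Hom^\bullet(\ic_b,\ic_{b'})$, for $b,b'\in\PC$. The matrix $C$ is congruent to the identity modulo $v$, so it is invertible. The rows of $V(1)$ are the formal characters of the simple modules, so $V$ has rank $|\PC|$ by Theorem~\ref{indep}. Hence the product has rank $|\PC|$.
\end{proof}

Theorem~\ref{main} also classifies certain representations of $p$-adic groups.

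\begin{cor}
Let $G$ and $\ell$ be as in Theorem~\ref{main}. Let $\mathbf G$ be the split group dual to $G$ over a non-archimedean local field whose residue field has $q$ elements, with $\ell\nmid q(q-1)$. Then the irreducible smooth $k$-representations of $\mathbf G$ with nonzero Iwahori-fixed vectors are parametrized by the pairs $(t,b)$, where $t\in T(k)/W$ and $b$ lies in the corresponding set $\PC$.
\end{cor}

\begin{proof}
An Iwahori subgroup has pro-order prime to $\ell$, so it defines an idempotent in the Hecke algebra of $\mathbf G$. Taking fixed vectors therefore gives a bijection from these representations to the simple $H_k$-modules.
\end{proof}

\section{Construction of the Simple Modules}

In this section, either $R=\CM$ and $G,t,q$ are arbitrary, or $R=\OM$ and we are in the situation of Theorem~\ref{main}. In both cases, the difference of two distinct elements among $1$, $q^{\pm1}$ and the $\mu(\lambda)$, for $\mu\in X$ and $\lambda\in\Lambda$, is a unit of $R$.

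We first replace $H_R$ by a graded algebra and identify that algebra geometrically. The method is Lusztig's \cite{Lu}, in the form used for quiver Hecke algebras and their generalizations \cite{VV,Sa}. We give the details because we need it over $\OM$.

\subsection{}

Let $S$ be the symmetric algebra of $X\otimes R$, with $X$ in degree $2$, and let $\wh S$ be its completion at the origin. Let $\mathfrak a\subset R[X]$ be the augmentation ideal.

\begin{lem}\label{log}
There is a $W$-equivariant isomorphism $\eta:\wh S\to\varprojlim R[X]/\mathfrak a^n$ that sends each root $\alpha$ to a unit multiple of $\theta_\alpha-1$.
\end{lem}

\begin{proof}
For $R=\CM$, take $\eta(\mu)=\log\theta_\mu$.

For $R=\OM$, choose a finite $W$-stable set $\Psi\subset X$ such that
\[
\beta:X^\vee\otimes\OM\to X\otimes\OM,\qquad \beta(\xi)=\sum_{\mu\in\Psi}\langle\mu,\xi\rangle\mu
\]
is invertible. For a classical factor, take the weights of the natural representation. For an exceptional factor take the roots, since the discriminant of the Killing form on the coroot lattice involves only bad primes. Define
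\[
\eta(\beta(\xi))=\sum_{\mu\in\Psi}\langle\mu,\xi\rangle(\theta_\mu-1).
\]
This is equivariant and induces the identity $X\otimes\OM\to\mathfrak a/\mathfrak a^2$, so it extends to an isomorphism of completions.

Given a root $\alpha$, choose $\nu\in X$ with $\langle\nu,\alpha^\vee\rangle=1$. Then $\eta(\alpha)=\eta(\nu)-s_\alpha\eta(\nu)$ is divisible by $\theta_\alpha-1$. Comparing linear terms shows that the quotient has constant term $1$.
\end{proof}

\subsection{}

The algebra $H_R$ acts faithfully on $R[X]$ by the Demazure--Lusztig operators
\begin{equation}\label{DL}
T_\alpha=q+c_\alpha(s_\alpha-1),\qquad c_\alpha=\frac{q-\theta_\alpha}{1-\theta_\alpha}.
\end{equation}
The subalgebra $R[X]^W$ is central. Complete both $H_R$ and $R[X]$ at the kernel of evaluation $R[X]^W\to R$ at $t$. The completion of $R[X]$ is the product of its completions at the points of $\Lambda$. Translating each point to $1$ and applying Lemma~\ref{log}, we identify it $W$-equivariantly with $\bigoplus_{\lambda\in\Lambda}\wh Se_\lambda$, where the $e_\lambda$ are idempotents. The completed Hecke algebra $\wh H$ acts faithfully on this module, by flatness.

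Note that $s_\alpha\lambda=\lambda$ if and only if $\alpha(\lambda)=1$. For $\alpha\in\Pi$, define an operator on $\bigoplus_\lambda Se_\lambda$ by
\[
\psi_\alpha(fe_\lambda)=
\begin{cases}
\alpha^{-1}(f-s_\alpha f)\,e_\lambda&\text{if }\alpha(\lambda)=1,\\
\alpha^{[\alpha(\lambda)=q^{-1}]}\,s_\alpha(f)\,e_{s_\alpha\lambda}&\text{otherwise.}
\end{cases}
\]
Let $A$ be the algebra of operators generated by $S$, the projections $e_\lambda$, and the $\psi_\alpha$. Choose a reduced word for each $w\in W$ and let $\psi_w$ be the corresponding product. Place the generator of $Se_\lambda$ in degree $-n(\lambda)$, where
\[
n(\lambda)=\#\{\alpha\in\Phi^+\mid\alpha(\lambda)=q\}.
\]
Then $A$ is graded, and $\psi_we_\lambda$ has degree $\delta(w,\lambda)$.

For $J\subset\Pi$, let $H_J$ and $A_J$ be the subalgebras obtained by using only the $T_\alpha$ or $\psi_\alpha$ with $\alpha\in J$. Thus $H_J$ is the affine Hecke algebra of a Levi subgroup. Let $W^J=\{w\mid w\alpha>0\text{ for all }\alpha\in J\}$.

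\begin{prop}\label{basis}
The elements $\psi_we_\lambda$ form a basis of $A$ over $S$ and of $\wh H$ over $\wh S$. The $\psi_w$ with $w\in W^J$ form a basis of $A$ as a right $A_J$-module.
\end{prop}

\begin{proof}
At a point $\mu\in\Lambda$, the function $c_\alpha$ is a unit times $\alpha^{[\alpha(\mu)=q]-[\alpha(\mu)=1]}$. So \eqref{DL} gives
\[
T_\alpha e_\lambda=u\,\psi_\alpha e_\lambda+fe_\lambda,\qquad u\in\wh S^\times,\ f\in\wh S.
\]
Consequently $T_we_\lambda$ is a unit times $\psi_we_\lambda$, modulo terms of smaller length. The $T_we_\lambda$ form a basis of $\wh H$, hence so do the $\psi_we_\lambda$. In particular $A\subset\wh H$. A homogeneous element has homogeneous coefficients in this basis, which proves the assertion for $A$. The last statement follows in the same way, using reduced words adapted to the factorization $W=W^JW_J$.
\end{proof}

Let $F$ be $\CM$ if $R=\CM$, and one of $k,\KM,\CM$ if $R=\OM$. The proposition identifies $\CC_F$ with the category of finite-dimensional $F\otimes A$-modules on which $X$ acts nilpotently. This identification respects induction from and restriction to the subalgebras indexed by $J$.

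The algebra $A$ is finite over its central subalgebra $S^W$. The simple objects of $\CC_F$ are therefore the simple modules of a finite-dimensional graded quotient of $F\otimes A$. Each admits a grading, unique up to shift, and they correspond to the indecomposable graded projective modules up to shift \cite{GG}.

\subsection{}\label{sec-ext}

The variety $(G/B)^t$ is the disjoint union of the subvarieties
\[
\BC_\lambda=\{gB\mid g^{-1}tg\in\lambda U\},\qquad\lambda\in\Lambda.
\]
Each is a copy of the flag variety of $G_t$. The part $\wt\NC_\lambda$ of $\wt\NC$ over $\BC_\lambda$ is a vector bundle of rank $n(\lambda)$. Let $\SC_\lambda$ be the corresponding summand of $\SC_R$. Chern classes of line bundles on $G/B$ identify $H^\bullet_{G_t}(\wt\NC_\lambda;R)$ with $S$. Thus the equivariant extension algebra
\[
E=\Hom^\bullet(\SC_R,\SC_R)
\]
acts on $\bigoplus_\lambda Se_\lambda$, which is graded as above up to an overall shift.

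\begin{prop}\label{ext}
This action identifies $E$ with $A$.
\end{prop}

\begin{proof}
As in \cite[\S8.6]{CG}, $E$ is the equivariant Borel--Moore homology of $Z=\wt\NC\times_{\NC_q}\wt\NC$, acting by convolution. Partition $Z$ into pieces $Z_{w,\lambda}$ according to the relative position $w$ of the two flags and the component $\BC_\lambda$ containing the source flag. We normalize $w$ so that the target flag lies in $\BC_{w\lambda}$. The union of the pieces with $l(w)\leq n$ is closed.

Each piece is a vector bundle over a $G_t$-orbit whose stabilizer is connected, solvable and of maximal rank. Its equivariant homology is therefore even, and free of rank one over $S$. So the classes $z_{w,\lambda}$ of the closures form an $S$-basis of $E$.

By the localization formula, $z_{w,\lambda}$ acts on $Se_\lambda$ as
\begin{equation}\label{lead}
\pm\Bigl(\prod_{\alpha>0,\ w^{-1}\alpha<0}\alpha^{[\alpha(w\lambda)=q]-[\alpha(w\lambda)=1]}\Bigr)w+\sum_{y<w}r_y\,y
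\end{equation}
for some rational functions $r_y$. In particular, the action is faithful.

Let $\alpha$ be simple. If $\alpha(\lambda)=1$, then $z_{s_\alpha,\lambda}$ acts by pushing and pulling along a $\mathbb P^1$-bundle. Otherwise it acts by restricting to a subbundle and pushing into $\wt\NC_{s_\alpha\lambda}$, where that subbundle has codimension $[\alpha(\lambda)=q^{-1}]$. In both cases $z_{s_\alpha,\lambda}=\pm\psi_\alpha e_\lambda$, so $A\subset E$.

Finally, $\psi_we_\lambda$ has the same leading term as \eqref{lead}, up to sign. The two bases are thus related by a triangular matrix with diagonal entries $\pm1$.
\end{proof}

For $R=\OM$, the module $E$ is free, so the proposition remains true after base change to $k$ or $\KM$. It follows that the simple objects of $\CC_F$ correspond to the indecomposable summands of $\SC_F$ up to shift. Let $\varepsilon\in F\otimes A$ be the projector onto such a summand, and let $L$ be the corresponding simple module. The summands we meet below have endomorphism rings with residue field $F$, so
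\begin{equation}\label{mult}
[M:L]=\dim\varepsilon M\qquad\text{for all }M\in\CC_F.
\end{equation}
For $F=\CM$, this defines the modules $L_b^\CM$ for $b\in\PC$.

\subsection{}

Now take $R=\OM$. We check the hypotheses of \cite{JMW}.

\begin{lem}\label{stab}
For $x\in\NC_q$, the order of $\Gamma_x$ is prime to $\ell$. The equivariant cohomology of any $\OM$-free equivariant local system on the orbit of $x$ is even and $\OM$-free.
\end{lem}

\begin{proof}
Complete $x$ to an $\mathfrak{sl}_2$-triple whose other members have $\Ad(t)$-eigenvalues $1$ and $q^{-1}$. The stabilizer of $x$ in $G_t$ is the semidirect product of a unipotent group and the centralizer $C$ of $t$ and the triple.

Let $P\subset C$ be a finite abelian $\ell$-group. Since $\ell$ is good and the derived subgroup is simply connected, the centralizer of an $\ell$-element of $G$ is a Levi subgroup. These hypotheses pass to Levi subgroups, so $M=Z_G(P)$ is a Levi subgroup. The group $Z(M)/Z(M)^\circ$ is a quotient of $Z(G)/Z(G)^\circ$, whose order is prime to $\ell$. Hence $P\subset Z(M)^\circ$. Moreover $Z(M)^\circ\subset C$, because $M$ contains $t$ and $\Lie M$ contains the triple.

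Thus every such $P$ lies in a torus of $C$. An $\ell$-element of $C/C^\circ$ lifts to an $\ell$-element of $C$, so $C/C^\circ$ has order prime to $\ell$. By Borel's theorem \cite{Bo}, $\ell$ is not a torsion prime for $C^\circ$, so $H^\bullet_{C^\circ}(\mathrm{pt};\OM)$ is even and free. Taking $\Gamma_x$-invariants proves the last assertion.
\end{proof}

In particular, the labels over $k$, $\OM$, $\KM$ and $\CM$ are naturally the same. One more fact is needed, and Section~\ref{sec-comp} is devoted to it. It holds for every prime $\ell$ and every $G$ with simply connected derived subgroup.

\begin{prop}\label{inj}
For $q\in k^\times\smallsetminus\{1\}$ and $t\in T(k)$, the map $d$ is injective.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
De Concini, Lusztig and Procesi proved that the integral cohomology of $\BC_x^t$ is torsion-free and vanishes in odd degrees \cite[Thm.~3.9]{DLP}. Each $\SC_\lambda$ is self-dual, so $\SC_\OM$ is a parity complex. By Lemma~\ref{stab} and \cite[\S2]{JMW}, it is a direct sum of shifts of parity sheaves $\EC_b$, with $b$ running over some set $\PC'$ of labels. The complexes $k\otimes\EC_b$ are indecomposable and pairwise distinct up to shift. So $\PC'$ parametrizes the simple objects of $\CC_k$.

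For $b\in\PC'$, the complex $\KM\otimes\EC_b$ is a summand of $\SC_\KM$ up to shift, hence semisimple. It contains $\ic_b$ once, and its other summands are supported on the boundary of the orbit. Therefore $\PC'\subset\PC$. Proposition~\ref{inj} gives $|\PC|\leq|\PC'|$. This proves (1).

Let $\varepsilon_b\in A$ be a projector onto a shift of $\EC_b$. The rank of $\varepsilon_{b'}$ on a lattice in $L_b^\CM$ can be computed over either field. Over $k$ it is the decomposition number, by \eqref{mult}. Over $\CM$ it is the total multiplicity of $\ic_b$ in $\KM\otimes\EC_{b'}$. This proves (2).

The algebra $k\otimes A$ acts on $H^\bullet(\SC_k)_x=H^\bullet(\BC_x^t;k)$, commuting with $\Gamma_x$. This module is graded and finite-dimensional, so it lies in $\CC_k$. The image of $\varepsilon_b$ on it is $H^\bullet(k\otimes\EC_b)_x$. Now (3) follows from \eqref{mult} and the support of $\EC_b$.
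\end{proof}

\section{Comparison with Characteristic Zero}\label{sec-comp}

We prove Theorem~\ref{indep} and Proposition~\ref{inj} by induction on the semisimple rank. Both are clear for a torus.

\subsection{}\label{sec-factors}

Let $G_1,\dots,G_m$ be the quasi-simple factors of the derived subgroup, and write $t=zt_1\cdots t_m$ with $z\in Z(G)^\circ$ and $t_i\in T\cap G_i$. If $t$ has finite order prime to $\ell$, we may choose $z$ and the $t_i$ with the same property.

When $\mu$ is a character of $G$, the element $\theta_\mu$ is central and acts on a simple object by $\mu(z)$. Twist by the automorphism $\theta_\mu\mapsto\mu(z)^{-1}\theta_\mu$ of the Hecke algebra that fixes the $T_w$. The simple objects then become those of the derived subgroup, which are the tensor products of simple objects for the pairs $(G_i,t_i)$. This works over both $\CM$ and $k$, and is compatible with formal characters and with $d$.

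We may therefore assume that $G$ is quasi-simple. Write $i_J$ and $r_J$ for induction from and restriction to $H_J$. Call a class $Y\in K_0(\CC_\CM)$ \emph{cuspidal} if $r_JY=0$ for all $J\subsetneq\Pi$. Restriction commutes with $d$ and preserves formal characters. By induction, any class in the kernel of $d$ is cuspidal. If $q\neq\pm1$, so is any class with zero formal character.

\begin{prop}\label{cusp}
Let $G$ be quasi-simple. If $q=-1$, assume that $G$ is of type $A$ or of exceptional type. Then every cuspidal class is zero.
\end{prop}

This implies Theorem~\ref{indep}. It also gives the inductive step for Proposition~\ref{inj}, except in one case, which we treat in Section~\ref{sec-minus}. We prove it in the next three subsections.

\subsection{}

Put $\Phi_a=\{\alpha\in\Phi\mid\alpha(t)=a\}$. The element $t$ is \emph{isolated} if $\Phi_1$ has the same rank as $\Phi$.

An element of $W$ is \emph{elliptic} if it fixes no nonzero vector of $X\otimes\QM$. We use two facts from \cite[\S\S3.1--3.2]{GP}. First, any element of $W$ can be brought to minimal length in its conjugacy class by successive conjugations by simple reflections, none of which increases the length. Second, a non-elliptic element of minimal length in its class lies in $W_J$ for some $J\subsetneq\Pi$. The next argument is a localized form of the usual way of spanning cocenters; compare \cite{CH}.

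\begin{lem}\label{noniso}
If $t$ is not isolated, every cuspidal class $Y$ is zero.
\end{lem}

\begin{proof}
Let $\tau:\wh H\to\CM$ be the trace on $Y$. It suffices to prove that $\tau=0$. Let $\wh H_{\leq n}$ be the span of the elements $fT_w$ with $l(w)\leq n$ and $f\in\bigoplus_\lambda\wh Se_\lambda$. Suppose that $\tau$ vanishes on $\wh H_{\leq n-1}$, and let $l(w)=n$. We must show that $\tau(fT_w)=0$ for all $f$.

Let $s$ be a simple reflection with $sws\neq w$ and $l(sws)\leq n$. Then $sw<w$ or $ws<w$. In the first case, write $w=su$. We have
\[
\tau(fT_w)=\tau(T_s\,s(f)\,T_u)=\tau(s(f)\,T_uT_s).
\]
This is $\tau(s(f)T_{sws})$ if $l(sws)=n$, and is zero otherwise. The second case is symmetric. So we may assume that $w$ has minimal length in its class.

If $w$ is not elliptic, then $fT_w$ lies in the completion of a proper $H_J$, and its trace vanishes because $r_JY=0$.

Suppose that $w$ is elliptic. The stabilizer in $W$ of any $\lambda\in\Lambda$ is generated by the reflections in a conjugate of $\Phi_1$. Since $t$ is not isolated, it contains no elliptic element. Thus $w\lambda\neq\lambda$, and so $e_\lambda T_we_\lambda\in\wh H_{\leq n-1}$. Hence
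\[
\tau(fT_w)=\sum_\lambda\tau(fe_\lambda T_we_\lambda)=0.\qedhere
\]
\end{proof}

\subsection{}

For isolated $t$ we use the grading. Let $\KC^{(n)}\subset\QM\otimes K_0(\CC_\CM)$ be spanned by the modules induced from the $H_I$ with $|I|\leq n$, and put $\KC^{(-1)}=0$. Call a class \emph{induced} if it lies in $\KC^{(|\Pi|-1)}$. The following argument comes from \cite[\S5]{BDK}.

\begin{lem}\label{bdk}
A class that is both cuspidal and induced is zero.
\end{lem}

\begin{proof}
Filtering by length gives the Mackey formula in the Grothendieck group,
\[
i_Jr_Ji_I\sigma=\sum_w i_{J\cap wI}\bigl(w\cdot r_{I\cap w^{-1}J}\,\sigma\bigr),
\]
where $w$ runs over the minimal representatives of $W_J\backslash W/W_I$.

We also have $[i_{wI}(w\sigma)]=[i_I\sigma]$ whenever $wI\subset\Pi$. Indeed, twist $\sigma$ by a generic point of the connected center of the Levi subgroup. Then every root made negative by $w$ takes values outside $\{1,q^{\pm1}\}$ on the weights, so the intertwining operator is an isomorphism. Traces depend algebraically on the twist, so they agree for all twists. This argument is valid for every $q$.

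Let $m(I,J)=\#\{w\mid wI=J\}$ and $m_J=\sum_I m(I,J)$. If $m(I,J)\neq0$, then $m_I=m_J$. The two identities show that
\[
\sum_{|J|=n}m_J^{-1}\,i_Jr_J
\]
preserves $\KC^{(n)}$ and $\KC^{(n-1)}$, and acts as the identity on their quotient. For $n<|\Pi|$ it kills cuspidal classes. A cuspidal class in $\KC^{(n)}$ therefore lies in $\KC^{(n-1)}$, and we conclude by descending induction.
\end{proof}

Now put
\[
N=|\Phi_q|-|\Phi_1|.
\]
If $w_0$ is the longest element of $W$, then $\delta(w_0,\lambda)=N$ for every $\lambda\in\Lambda$.

\begin{lem}\label{casimir}
If $N\neq0$, every cuspidal class $Y$ is zero.
\end{lem}

\begin{proof}
For $M\in\CC_\CM$, consider the complex
\[
i_\emptyset r_\emptyset M\longrightarrow\bigoplus_{|J|=1}i_Jr_JM\longrightarrow\cdots\longrightarrow M,
\]
whose differentials are the natural projections, with signs. We have $i_Jr_JM=\bigoplus_{w\in W^J}T_w\otimes M$. Filter the complex by $l(w)$. The part of the associated graded complex indexed by $w$ is the tensor product of $M$ with the augmented cochain complex of the simplex on $\{\alpha\in\Pi\mid w\alpha>0\}$. It is acyclic unless $w=w_0$. So the complex has cohomology only at its left end. Call that cohomology $D(M)$.

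Kato's theorem \cite{Ka} states that
\[
\sum_J(-1)^{|J|}[i_Jr_JM]=[M^*],
\]
where $M^*$ is the twist of $M$ by the Iwahori--Matsumoto involution of $H_\CM$. Hence $D$ permutes the simple modules. Write $D(L_b)\cong L_{b^*}$.

If $M$ is a graded $A$-module, the complex is graded. By Proposition~\ref{basis}, the graded dimension of $D(M)$ is
\[
\sum_J(-1)^{|J|}\sum_{w\in W^J}\sum_\lambda v^{\delta(w,\lambda)}\dim_v e_\lambda M=v^N\dim_vM,
\]
since only $w_0$ survives the sum over $J$. Allow gradings by $\QM$, and normalize the grading of each $L_b$ so that its average degree is zero. Then $D(L_b)$ has average degree $N$. In the graded Grothendieck group we obtain
\begin{equation}\label{graded}
v^N[L_{b^*}]=(-1)^{|\Pi|}[L_b]+\sum_{J\subsetneq\Pi}(-1)^{|J|}\,i_Jr_J[L_b].
\end{equation}

Write $Y=\sum_b a_b[L_b]$, and let $\wt Y$ be the graded class with the same integer coefficients. Since $Y$ is cuspidal, $r_J\wt Y$ vanishes at $v=1$ for every $J\subsetneq\Pi$. Multiply \eqref{graded} by $a_b$ and sum over $b$. Setting $v=1$ gives $a_{b^*}=(-1)^{|\Pi|}a_b$. Hence
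\[
(-1)^{|\Pi|}(v^N-1)\,\wt Y=\sum_{J\subsetneq\Pi}(-1)^{|J|}\,i_J(r_J\wt Y).
\]

Now differentiate at $v=1$. Because $r_J\wt Y$ vanishes there, the derivative of $i_J(r_J\wt Y)$ is obtained by inducing the derivative of $r_J\wt Y$. Thus $NY$ is induced, and Lemma~\ref{bdk} gives $Y=0$.
\end{proof}

The number $N$ plays the part that the Casimir eigenvalue plays in the Gabber--Kac theorem on defining relations \cite{GK}.

\subsection{}

To finish the proof of Proposition~\ref{cusp}, we check that $N\neq0$ when $t$ is isolated. If $\Phi_q$ is empty, then $N=-|\Phi_1|<0$. So assume that $\Phi_q$ is nonempty. In particular, $t$ is not central.

By the theory of Borel and de Siebenthal, there is a simple root, with coefficient $m\geq2$ in the highest root, such that after conjugating $t$ we have
\[
\alpha(t)=e^{2\pi i\,c(\alpha)/m}\qquad(\alpha\in\Phi),
\]
where $c(\alpha)$ is the coefficient of that simple root in $\alpha$. This does not occur in type $A$. In types $B$, $C$ and $D$ it forces $m=2$ and $q=-1$, which we have excluded.

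The exceptional cases are listed below. The last column gives $|\Phi_q|$ for $q=e^{\pm2\pi ij/m}$, with $1\leq j\leq m/2$.
\[
\begin{array}{c|l|c|c|l}
G&\Phi_1&m&|\Phi_1|&|\Phi_q|\\ \hline
G_2&A_1A_1&2&4&8\\
&A_2&3&6&3\\ \hline
F_4&C_3A_1&2&20&28\\
&B_4&2&32&16\\
&A_2A_2&3&12&18\\
&A_3A_1&4&14&8,\,18\\ \hline
E_6&A_5A_1&2&32&40\\
&A_2A_2A_2&3&18&27\\ \hline
E_7&D_6A_1&2&62&64\\
&A_7&2&56&70
\end{array}
\qquad
\begin{array}{c|l|c|c|l}
G&\Phi_1&m&|\Phi_1|&|\Phi_q|\\ \hline
E_7&A_5A_2&3&36&45\\
&A_3A_3A_1&4&26&32,\,36\\ \hline
E_8&D_8&2&112&128\\
&E_7A_1&2&128&112\\
&A_8&3&72&84\\
&E_6A_2&3&78&81\\
&D_5A_3&4&52&64,\,60\\
&A_7A_1&4&58&56,\,70\\
&A_4A_4&5&40&50,\,50\\
&A_5A_2A_1&6&38&36,\,45,\,40
\end{array}
\]
In no case is $|\Phi_q|$ equal to $|\Phi_1|$. Lemmas~\ref{noniso} and~\ref{casimir} now prove Proposition~\ref{cusp}, and with it Theorem~\ref{indep}.

\subsection{}\label{sec-minus}

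It remains to prove Proposition~\ref{inj} when $q=-1$ and $G$ is of type $B$, $C$ or $D$. Here $N$ can vanish. Note that $\ell$ is odd, because $q\neq1$ in $k$.

In the Iwahori--Matsumoto presentation, the affine Hecke algebra is the Hecke algebra of an affine Coxeter group, extended by the $2$-group $\Omega=X/\ZM\Phi$. A proper subset $I$ of the simple affine reflections generates a finite Hecke algebra $\mathcal H_I$, whose factors are of types $A$, $B$ and $D$. We use the following published results.
\begin{enumerate}
\item[(a)] Modulo commutators, $H_\CM$ is spanned by the subalgebras $H_J$ with $J\subsetneq\Pi$, together with the subalgebras $\mathcal H_I\rtimes\langle\omega\rangle$, where $\omega\in\Omega$ normalizes $I$ \cite{HN1,HN2}.
\item[(b)] At $q=-1$, the algebra $\mathcal H_I$ has the same number of simple modules over $k$ as over $\CM$ \cite{AM,Ge2}.
\item[(c)] The decomposition matrix from the generic algebra $\mathcal H_I$ to its specialization over $k$ contains a unitriangular square submatrix involving all the simple $k$-modules \cite{Ge1}. This decomposition map factors through the complex specialization at $q=-1$ \cite{GR}.
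\end{enumerate}

\begin{lem}\label{finite}
At $q=-1$, the decomposition map from $\CM$ to $k$ is injective for $\mathcal H_I\rtimes\langle\omega\rangle$.
\end{lem}

\begin{proof}
Let $Q$ be the matrix of the decomposition map from $\CM$ to $k$ for $\mathcal H_I$. By (b) and (c), $Q$ is square, and $PQ$ is unitriangular for some square matrix $P$ with non-negative integer entries. The permanents of $P$ and $Q$ are positive, and their product is at most the permanent of $PQ$, which is $1$. So $Q$ has permanent $1$.

There is therefore a unique bijection $L\mapsto\bar L$ between the two sets of simple modules along which $Q$ is nonzero. With respect to this bijection, $Q$ is unitriangular for the partial order generated by its nonzero entries. By uniqueness, the bijection and the order are $\omega$-invariant.

Now apply Clifford theory to the cyclic group $\langle\omega\rangle$, whose order is prime to $\ell$. Over either field, a simple module of $\mathcal H_I\rtimes\langle\omega\rangle$ restricts to the multiplicity-free sum of one orbit of simple $\mathcal H_I$-modules. The simple modules over a given orbit are permuted transitively by twisting with characters of $\langle\omega\rangle$, and their number is the order of the stabilizer of a point of the orbit.

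The reduction of a simple module over the orbit of $L$ has exactly one composition factor over the orbit of $\bar L$. Its other factors lie over lower orbits. Taking this distinguished factor commutes with twisting, so it gives a bijection between the simple modules over the two orbits. The decomposition matrix is again unitriangular.
\end{proof}

Let $Y$ lie in the kernel of $d$. By Section~\ref{sec-factors} it is cuspidal, so its trace vanishes on each $H_J$ with $J\subsetneq\Pi$. Its restriction to each $\mathcal H_I\rtimes\langle\omega\rangle$ reduces to zero, and so is zero by Lemma~\ref{finite}. By (a), the trace of $Y$ vanishes on all of $H_\CM$. Hence $Y=0$. This completes the proof of Proposition~\ref{inj} and of Theorem~\ref{main}.

\end{document}
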